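\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cX{{\mathcal X}}
\newcommand\bE{{\mathbb E}}
\newcommand\bN{{\mathbb N}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\vt{\vartheta}
\newcommand\bD{{\mathbf D}}
\newcommand\uv{{\mathbf 1}}
\newcommand\sB{{\mathsf B}}
\newcommand\sL{{\mathsf L}}
\newcommand\sv{{\mathsf v}}
\newcommand\fh{{\mathfrak h}}
\newcommand\la{\langle}
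\newcommand\ra{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{The heat equation from a fast-slow Hamiltonian system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a lattice of geodesic flows on a negatively curved manifold, coupled by a small potential. Dolgopyat and Liverani showed that, if the manifold has dimension at least three, the energies of finitely many such flows converge to a diffusion as the coupling vanishes. We extend their theorem to surfaces and then take the hydrodynamic limit of the diffusion. Out of equilibrium, for all times and in any lattice dimension, the temperature profile converges in probability to the solution of a nonlinear heat equation with conductivity proportional to $\theta^{-3/2}$.
\end{abstract}
\maketitle

\section{Introduction}

The diffusion of heat in an insulating solid should be a consequence of the Hamiltonian motion of its constituents, but this has not been proved for any realistic model (see \cite{BLR,Li2} for surveys). For lattices of weakly interacting chaotic cells, Gaspard and Gilbert \cite{GG} proposed to split the problem in two. First one sends the interaction to zero in a finite system, and looks for an autonomous \emph{mesoscopic} equation for the energies of the cells. Then one takes the hydrodynamic limit of that equation.

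Dolgopyat and Liverani \cite{DL} carried out the first step when each cell is the geodesic flow of a negatively curved manifold of dimension $d\geq3$. They left open both the case $d=2$ and the second step. These two problems are discussed in \cite{Li2}, and the second is again described as unresolved in \cite{CLO}. The difficulty is that the mesoscopic diffusion is not of gradient type, degenerates at zero energy and slows down at high energy. Varadhan's non-gradient method \cite{Va} requires a spectral gap estimate which is not known for it. The closest earlier work is that of Liverani, Olla and Sasada \cite{LOS}. They obtain the linearized heat equation for equilibrium fluctuations of a chain, assuming the spectral gap and an approximate product form of the diffusion coefficient. They leave these assumptions unverified for the model of \cite{DL}.

Diffusion of energy has been established in other settings. Bricmont and Kupiainen \cite{BK} treat coupled maps with a conservation law. Canestrari, Liverani and Olla \cite{CLO} derive the linear heat equation for the mean energy of a harmonic chain driven by an external chaotic force. Komorowski, Olla and Simon \cite{KOS} prove a law of large numbers for the energy of a harmonic chain with noise. For dilute gases see \cite{DHM}.

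In this paper we solve both problems. We prove the weak coupling limit for every $d\geq2$, and we show that the hydrodynamic limit of the resulting diffusion is
\[
\tfrac d2\,\partial_t\theta=\kappa\dive\big(\theta^{-3/2}\nabla\theta\big),\qquad \kappa>0 .
\]
Thus the nonlinear heat equation follows from an autonomous Hamiltonian dynamics by two successive limits. The only randomness is in the initial condition, and no unproved hypothesis is made.

Our framework is Yau's relative entropy method \cite{Ya}, which was adapted to non-gradient systems in \cite{FUY}. We combine it with the local equilibrium argument of \cite{GPV} and with a compactness argument modelled on two-scale convergence \cite{Al}. The main step is to prove Varadhan's decomposition of closed forms without a spectral gap. For Gaussian Ginzburg--Landau fields, Savu \cite{Sav} studied this decomposition by Hermite expansion and Fourier analysis. We follow that idea, using the correspondence between Laguerre polynomials and particle systems known from duality theory \cite{FG}. What makes it work here is a smoothing estimate in a weighted norm which is not equivalent to the one in which the expansion is orthogonal. For exclusion processes, another way around Varadhan's argument is given in \cite{FGW}.

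Section \ref{sec:model} describes the model, states the theorems and reduces them to the results proved later. Section \ref{sec:heu} is an informal guide. In section \ref{sec:zero} we prove that zero energy is never reached. Closed forms are studied in section \ref{sec:closed} and the conductivity in section \ref{sec:cond}. Sections \ref{sec:local} and \ref{sec:entropy} contain the hydrodynamic limit. Appendix \ref{app:av} states the result we take from \cite{DL}, and Appendix \ref{app:a} establishes the properties of the diffusion coefficient.

\section{The model and the results}\label{sec:model}

Let $M$ be a closed connected $\cC^\infty$ Riemannian manifold of dimension $d\geq2$ and strictly negative curvature, and set $\alpha=d/2$. We write $g^t$ for the geodesic flow on the unit tangent bundle $T^1M$ and $m$ for the normalized Liouville measure. Let $\Lambda$ be a finite connected simple graph with at least two vertices. Each bond $b=(x,y)$ is counted once, with an arbitrary orientation. On $(T^*M)^\Lambda$ consider the Hamiltonian
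\begin{equation}\label{eq:ham}
H_\ve=\sum_{x\in\Lambda}e_x+\ve\sum_{b=(x,y)}V(q_x,q_y),\qquad e_x=\tfrac12|p_x|^2 .
\end{equation}
The potential $V\in\cC^\infty(M^2,\bR)$ is symmetric, and we assume that\footnote{In \cite{DL} the potential is only asked to be non constant. If \eqref{eq:nondeg} fails, the particles do not interact and the limiting diffusion coefficient is zero. So \eqref{eq:nondeg} is needed there as well for the coefficient to be positive.}
\begin{equation}\label{eq:nondeg}
V\text{ is not of the form }V_1(q)+V_1(q').
\end{equation}
A particle of positive energy is described by $e_x$ and by its position and direction $\omega_x\in T^1M$. We call an initial law \emph{admissible} if it does not depend on $\ve$, the energies are almost surely positive, and the conditional law of $(\omega_x)$ given the energies is absolutely continuous with respect to $m^{\otimes\Lambda}$. In particular, the energies may be deterministic.

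For $\cE\in(0,\infty)^\Lambda$ and $b=(x,y)$ set
\[
h=\prod_z\cE_z^{\alpha-1},\qquad D_b=\partial_{\cE_y}-\partial_{\cE_x},\qquad D_b^*W=-h^{-1}D_b(hW).
\]
We will often use the identity
\begin{equation}\label{eq:Dstar}
D_b^*(\cE_x\cE_y\vf)=\alpha(\cE_y-\cE_x)\vf-\cE_x\cE_yD_b\vf .
\end{equation}
Let $a(r,s)$ be the variance of the energy current between two free particles, as defined in \eqref{eq:a-def}; it is called $\boldsymbol\beta^2$ in \cite{DL}. Put $a_b=a(\cE_x,\cE_y)$ and $j(\cE_x,\cE_y)=D_b^*a_b$. The mesoscopic generator is $\cL=-\sum_bD_b^*a_bD_b$. It corresponds to the equation
\begin{equation}\label{eq:sde}
d\cE_x=\sum_{y\sim x}j(\cE_x,\cE_y)\,dt+\sum_{y\sim x}\sqrt{2a(\cE_x,\cE_y)}\,dB_{xy},
\end{equation}
with one independent standard Brownian motion $B_{xy}=-B_{yx}$ for each bond.

\begin{thmm}\label{thm:meso}
Let $d\geq2$. For every admissible initial law and every $T>0$, the process $\{e_x(\ve^{-2}t)\}$ converges in law in $\cC^0([0,T],\bR^\Lambda)$, as $\ve\to0$, to the solution of \eqref{eq:sde} with the same initial energies. This solution is unique, and almost surely no energy ever reaches zero.

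Moreover $a(r,s)=rs\,G(r,s)$, where $G$ is symmetric, homogeneous of degree $-\frac32$, and smooth and strictly positive on $[0,\infty)^2\setminus\{0\}$.
\end{thmm}

In particular $a$ is continuous on $[0,\infty)^2$, with $a(0,0)=0$, and
\begin{equation}\label{eq:a-bound}
C^{-1}\frac{rs}{(r+s)^{3/2}}\leq a(r,s)\leq C\frac{rs}{(r+s)^{3/2}} .
\end{equation}

We now let the system grow. Fix any $\nu\geq1$, let $\Lambda_N=(\bZ/N\bZ)^\nu$ with its nearest neighbor bonds, and let $\bT^\nu=\bR^\nu/\bZ^\nu$. Bonds are oriented as the translates of $b_i=(0,\uv_i)$, where $\uv_1,\dots,\uv_\nu$ are the unit vectors. Configurations on $\Lambda_N$ are identified with periodic elements of $\Omega=[0,\infty)^{\bZ^\nu}$. The shifts are $(\tau_z\cE)_x=\cE_{x+z}$ and $\tau_zF=F\circ\tau_z$. A function on $\Omega$ is \emph{local} if it depends on finitely many coordinates.

The Gibbs law of the energy of one free particle at temperature $\vt>0$ is the Gamma law with density proportional to $r^{\alpha-1}e^{-r/\vt}$. Its mean is $\alpha\vt$. We denote by $\mu_\vt$ the product of these laws, on $\bZ^\nu$ or on a finite graph. We write $\mu=\mu_1$, and $\mu_0$ is the point mass at $\cE\equiv0$. For a positive function $\theta$ on $\bT^\nu$, let $\mu^N_\theta$ be the product law on $\Lambda_N$ with temperature $\theta(x/N)$ at $x$. Relative entropy is denoted by $\Ent(\cdot\,|\,\cdot)$.

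For a local function $F$ put $(\bD F)_i=\sum_{z}D_{b_i}\tau_zF$, which is a finite sum. Define
\begin{equation}\label{eq:kappa}
\kappa=\inf_F\sum_{i=1}^\nu\mu\Big(a_{b_i}\big(\delta_{i1}+(\bD F)_i\big)^2\Big),
\end{equation}
where $F$ ranges over the local polynomials.

\begin{thmm}\label{thm:macro}
Let $d\geq2$ and $\nu\geq1$. Then $0<\kappa<\mu(a_{b_1})$. Given a positive $\theta_0\in\cC^\infty(\bT^\nu)$, let $\theta$ solve\footnote{By the maximum principle $\min\theta_0\leq\theta\leq\max\theta_0$. The equation is therefore uniformly parabolic and has a unique smooth solution for all $t\geq0$ \cite{LSU}.}
\begin{equation}\label{eq:heat}
\alpha\,\partial_t\theta=\kappa\dive\big(\theta^{-3/2}\nabla\theta\big),\qquad\theta(0,\cdot)=\theta_0 .
\end{equation}
For each $N$, start the Hamiltonian system \eqref{eq:ham} on $\Lambda_N$ from an admissible law whose energy marginal $\varrho_N$ satisfies
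\begin{equation}\label{eq:init}
\Ent(\varrho_N\,|\,\mu^N_{\theta_0})=o(N^\nu).
\end{equation}
Then, for all $t\geq0$, $J\in\cC^0(\bT^\nu)$ and $\delta>0$,
\[
\lim_{N\to\infty}\limsup_{\ve\to0}\;\bP\bigg(\Big|\frac1{N^\nu}\sum_{x\in\Lambda_N}J\big(\tfrac xN\big)\,e_x(\ve^{-2}N^2t)-\alpha\int_{\bT^\nu}J(u)\theta(t,u)\,du\Big|\geq\delta\bigg)=0 .
\]
The same holds with $e_x$ replaced by $\vf(\tau_xe)$ and $\alpha\theta$ by $\mu_{\theta(t,u)}(\vf)$, for every continuous local $\vf$ of at most linear growth.
\end{thmm}

\begin{rem}
The basic example of initial law is the local Gibbs state, with density proportional to $\exp(-\sum_xe_x/\theta_0(x/N))$ with respect to $dq\,dp$. One may add to each $e_x$ its share of the interaction energy. At fixed $N$ this changes the law by $O(\ve)$ in total variation, which does not affect the conclusion.
\end{rem}

\begin{rem}
The limits in Theorem \ref{thm:macro} are taken one after the other. We give no explicit relation between $\ve$ and $N$, and we prove nothing at fixed $\ve>0$. The spectral gap problem of \cite{LOS} is bypassed, not solved.
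\end{rem}

\begin{rem}
The inequality $\kappa<\mu(a_{b_1})$ says that the conductivity is strictly smaller than the static average of the diffusion coefficient. See \cite{Sas} for the general relation between this fact and the failure of the gradient condition.
\end{rem}

We first show how the theorems follow from the results of the later sections.

\begin{proof}[{\bf Proof of Theorem \ref{thm:meso}}]
The statements on $a$ are Lemma \ref{lem:a}. The coefficients of \eqref{eq:sde} are thus smooth in $(0,\infty)^\Lambda$, so the solution is unique until an energy reaches zero. By Lemma \ref{lem:nozero} this never happens.

Suppose first that the initial energies are deterministic and that $(\omega_x)$ has a $\cC^1$ density. Let $\bP_\ve$ and $\bP_*$ be the laws of the rescaled energies and of the solution of \eqref{eq:sde}. Let $O_\delta$ be the open set of paths whose coordinates all exceed $\delta$ on $[0,T]$. With the notation of Theorem \ref{thm:DL}, for every open set $O$ of paths,
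\[
\liminf_{\ve\to0}\bP_\ve(O)\geq\liminf_{\ve\to0}\bP_{\ve,\delta}(O\cap O_\delta)\geq\tilde\bP_\delta(O\cap O_\delta)=\bP_*(O\cap O_\delta).
\]
By Lemma \ref{lem:nozero} the right side tends to $\bP_*(O)$ as $\delta\to0$. Hence $\bP_\ve\Rightarrow\bP_*$.

A general density for $(\omega_x)$ can be approximated in $L^1$ by $\cC^1$ densities, and this approximates $\bP_\ve$ in total variation, uniformly in $\ve$. Random initial energies are handled by conditioning and dominated convergence.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:macro}}]
The bounds on $\kappa$ are Lemma \ref{lem:kappa}. Let $A_N$ be the closed set of energy configurations for which the deviation in the statement is at least $\delta$. Let $\varrho_N(t)$ be the law at time $N^2t$ of the solution of \eqref{eq:sde} with initial law $\varrho_N$. By Theorem \ref{thm:meso}, the $\limsup$ in $\ve$ is at most $\varrho_N(t)(A_N)$.

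Under $\mu^N_{\theta(t)}$ the variables $\vf(\tau_x\cE)$ have a uniformly bounded exponential moment, and they split into a bounded number of independent families. The mean of their weighted average converges to $\int J(u)\mu_{\theta(t,u)}(\vf)\,du$. So Bernstein's inequality gives $\mu^N_{\theta(t)}(A_N)\leq Ce^{-cN^\nu}$ with $c>0$. By the entropy inequality \cite[Appendix 1]{KL},
\[
\varrho_N(t)(A_N)\leq\frac{\ln2+\Ent(\varrho_N(t)\,|\,\mu^N_{\theta(t)})}{\ln\big(1+1/\mu^N_{\theta(t)}(A_N)\big)} .
\]
The right side tends to zero by Proposition \ref{prop:entropy}.
\end{proof}

\section{Heuristic}\label{sec:heu}

This section only motivates the argument, and the proofs do not rely on it.

Put $\lambda=-1/\theta$. In local equilibrium the density $f$ of the mesoscopic process is close to $h\exp(\sum_x\lambda(x/N)\cE_x)$. The force $ND_b\ln(f/h)$ on a bond in direction $i$ is then $\partial_i\lambda$. This is not yet consistent, because the corresponding currents do not balance on the microscopic scale. The system corrects the force by a term of the form $\bD F$ which minimizes the dissipation. This leads to \eqref{eq:kappa}, and to the current $-\kappa_\theta\nabla\lambda$, where $\kappa_\theta$ is the same infimum at temperature $\theta$. Since $a$ is homogeneous of degree $\frac12$, we have $\kappa_\theta=\kappa\sqrt\theta$. Conservation of energy gives \eqref{eq:heat}.

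Three points need proof. The first is that the diffusion stays away from zero energy. A small energy behaves like the square of a $d$-dimensional Bessel process, so $d=2$ is critical. We use a capacity estimate, which treats all $d\geq2$ at once.

The second is that every possible limit of the force is a constant plus a limit of terms $\bD F$. The norm involved has the weight \eqref{eq:a-bound}. Without the factor $(r+s)^{-3/2}$, the Laguerre expansion turns the question into a problem on finitely many particles, which the Fourier transform solves. We show that Abel summation of the expansion still converges when the factor is present.

The third is that the local temperature might oscillate, or that energy might concentrate on a few sites. We allow both. The resulting errors grow at most linearly in the local energy, so the relative entropy controls them and Gronwall's inequality applies.

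\section{The mesoscopic equation: unreachability of zero energy}\label{sec:zero}

From now on we use only the properties of $a$ proved in Lemma \ref{lem:a}. The total energy is conserved by \eqref{eq:sde}, so the solution lives on an open simplex $\Delta_S=\{\cE\in(0,\infty)^\Lambda:\sum_x\cE_x=S\}$. Let $\pi_S$ be the probability measure on $\Delta_S$ with density proportional to $h$. It is the conditional law of $\mu$ given the total energy. Since $\Lambda$ is connected and $a>0$, the operator $\cL$ is elliptic on $\Delta_S$. It is the weighted Laplacian associated with the form
\[
\cD_S(f,g)=\sum_b\pi_S(a_b\,D_bf\,D_bg).
\]

\begin{lem}\label{lem:cutoff}
There are Lipschitz functions $0\leq\chi_n\leq1$ with compact support in $\Delta_S$ such that $\chi_n\to1$ pointwise and $\cD_S(\chi_n,\chi_n)\to0$.
\end{lem}
\begin{proof}
Let $\phi_n(r)$ be $0$ for $r\leq e^{-2n}$, $1$ for $r\geq e^{-n}$, and affine in $\ln r$ in between. Set $\chi_n=\prod_x\phi_n(\cE_x)$. By \eqref{eq:a-bound} we have $a(r,s)\leq Crs^{-1/2}$. Hence
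\[
\cD_S(\chi_n,\chi_n)\leq\frac C{n^2}\sum_x\sum_{y\sim x}\int_{\{e^{-2n}\leq\cE_x\leq e^{-n}\}}\cE_x^{-1}\cE_y^{-1/2}\,d\pi_S .
\]
Recall that $\alpha\geq1$. If $|\Lambda|\geq3$, the pair $(\cE_x,\cE_y)$ has a bounded density on $[0,S]^2$. If $|\Lambda|=2$, then $\cE_x$ has a bounded density and $\cE_y\geq S/2$ on the domain of integration for large $n$. In both cases each integral is $O(n)$.
\end{proof}

\begin{lem}\label{lem:nozero}
For every starting point in $(0,\infty)^\Lambda$, almost surely no coordinate of the solution of \eqref{eq:sde} reaches zero in finite time.
\end{lem}
\begin{proof}
We use the classical parabolicity argument, see \cite{Gr1}. Let $\mathfrak t$ be the exit time from $\Delta_S$ and put $\psi(\cE)=\bE_\cE(e^{-\mathfrak t})\in[0,1]$. This function is the decreasing limit of the solutions of $\cL\psi=\psi$ with boundary value $1$ on a smooth exhaustion of $\Delta_S$. By interior elliptic estimates it is smooth and satisfies $\cL\psi=\psi$. Therefore
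\[
\pi_S(\psi^2\chi_n^2)=-\cD_S(\psi,\psi\chi_n^2)\leq\sum_b\pi_S\big(a_b\psi^2(D_b\chi_n)^2\big)\leq\cD_S(\chi_n,\chi_n).
\]
Letting $n\to\infty$ gives $\psi=0$ almost everywhere, hence everywhere.
\end{proof}

The same cutoffs show that the boundary does not contribute to the usual identities for the density.

\begin{lem}\label{lem:density}
Suppose the initial law has a density $f_0$ with respect to $\mu$ which is bounded and bounded away from zero. Then the density $f_t$ at time $t$ obeys the same bounds and, for $t>0$, is smooth on each simplex. Moreover:
\begin{enumerate}[a)]
\item $\displaystyle\mu(f_T\ln f_T)+\int_0^T\sum_b\mu\big(a_b(D_bf_t)^2/f_t\big)\,dt=\mu(f_0\ln f_0)$.
\item If $\vf_t(\cE)$ is $\cC^1$ on $[0,T]\times[0,\infty)^\Lambda$ and has polynomial growth together with its first derivatives, then
\[
\mu(\vf_Tf_T)-\mu(\vf_0f_0)=\int_0^T\Big[\mu(f_t\,\partial_t\vf_t)-\sum_b\mu(a_b\,D_b\vf_t\,D_bf_t)\Big]dt .
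\]
\item Let $b=(x,y)$. Let $W$ be continuous on $[0,\infty)^\Lambda$, $\cC^1$ in the interior, and zero where $\cE_x\cE_y=0$. If $W^2/a_b$ and $D_b^*W$ have polynomial growth, then $\mu(W\,D_bf_t)=\mu(f_t\,D_b^*W)$ for $t>0$.
\end{enumerate}
\end{lem}
\begin{proof}
The diffusion of a weighted Laplacian, killed on exit, has as transition semigroup the self-adjoint semigroup of the closure of its form on $\cC^\infty_c$. This semigroup maps bounded functions to smooth ones \cite{Gr1,Gr2}. In our case it preserves the constants, by Lemma \ref{lem:nozero}. So on each simplex $f_t=e^{t\cL}f_0$, the bounds are preserved, and for $t>0$
\[
\frac d{dt}\pi_S(gf_t)=-\cD_S(g,f_t)
\]
for every $g$ in the form domain. If $g$ is bounded and smooth and $\cD_S(g,g)<\infty$, then $g\chi_n\to g$ in the form norm by Lemma \ref{lem:cutoff}, so $g$ is in the domain. This applies to $\vf_t$ and to $\ln f_t$, and gives a) and b) on each simplex. It remains to integrate over $S$.

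For c), integrate by parts on the segments with direction $D_b$. The boundary terms vanish because $f_t$ is bounded. Both sides converge absolutely by the Schwarz inequality.
\end{proof}

\section{Closed forms}\label{sec:closed}

For $\vt>0$, let $\cH_\vt$ be the Hilbert space of $\nu$-tuples $\xi=(\xi_1,\dots,\xi_\nu)$ of functions on $\Omega$ with
\[
\|\xi\|_\vt^2=\sum_i\mu_\vt(a_{b_i}\xi_i^2)<\infty .
\]
We extend $\xi$ to all bonds by $\xi_{b_i+z}=\tau_z\xi_i$. The constant tuples form a copy of $\bR^\nu$ in $\cH_\vt$. Let $\cX_\vt$ be the closure of $\{\bD F: F\text{ local polynomial}\}$.

A \emph{cycle} is a family $(Q_b)$ of local polynomials, only finitely many of them nonzero, such that $\sum_{b=(x,y)}D_b^*(\cE_x\cE_yQ_b)=0$. We call $\xi\in\cH_\vt$ \emph{closed} if
\[
\sum_{b=(x,y)}\mu_\vt(\cE_x\cE_yQ_b\,\xi_b)=0\qquad\text{for every cycle }(Q_b).
\]
Cycles form a vector space of countable dimension which does not depend on $\vt$.

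\begin{prop}\label{prop:closed}
Every closed $\xi\in\cH_\vt$ belongs to $\bR^\nu+\cX_\vt$.
\end{prop}

All these notions are preserved by the scaling $\cE\mapsto\vt\cE$. So we take $\vt=1$ in the rest of the section.

Define the Laguerre polynomials $\sL^\beta_k$ by $\sum_k\sL^\beta_k(r)z^k=(1-z)^{-\beta}e^{-rz/(1-z)}$. They are an orthogonal basis for the Gamma law of shape $\beta$, with squared norms $\beta(\beta+1)\cdots(\beta+k-1)/k!$. With $\sL^\beta_{-1}=0$, the generating function gives
\begin{equation}\label{eq:lag}
(\sL^\beta_k)'=-\sL^{\beta+1}_{k-1},\qquad \sL^\beta_k=\sL^{\beta+1}_k-\sL^{\beta+1}_{k-1}.
\end{equation}
For $b=(x,y)$ let $\mu^b=\alpha^{-2}\cE_x\cE_y\,\mu$. This is the product of Gamma laws with shape $\alpha+1$ at $x,y$ and shape $\alpha$ elsewhere.

A \emph{particle configuration} is a function $\eta:\bZ^\nu\to\{0,1,2,\dots\}$ with $|\eta|=\sum_z\eta_z<\infty$. Set $P_\eta=\prod_z\sL^\alpha_{\eta_z}(\cE_z)$, and let $P^b_\eta$ be the same product with $\alpha+1$ in place of $\alpha$ at $x$ and $y$. These are orthogonal bases of $L^2(\mu)$ and $L^2(\mu^b)$, and
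\begin{equation}\label{eq:norms}
1\leq\mu^b\big((P^b_\eta)^2\big)\leq(\alpha+1)^{|\eta|}.
\end{equation}
From \eqref{eq:lag} we get
\begin{equation}\label{eq:DP}
D_bP_\eta=P^b_{\eta-\delta_x}-P^b_{\eta-\delta_y},
\end{equation}
where a term is omitted if its index has a negative entry.

Under $\mu^b$ we can write $\cE_z=\frac12|\sv_z|^2$. Here the $\sv_z$ are independent standard Gaussian vectors, in $\bR^{d+2}$ for $z=x,y$ and in $\bR^d$ otherwise. With $\sv'$ an independent copy of $\sv$, the Mehler operator
\[
T_\rho g(\sv)=\bE\,g\big(\rho\sv+\sqrt{1-\rho^2}\,\sv'\big),\qquad \rho\in(0,1),
\]
preserves the functions of $\cE$. It is a symmetric Markov operator on $L^2(\mu^b)$. It satisfies $T_\rho T_\rho=T_{\rho^2}$ and $T_\rho P^b_\eta=\rho^{2|\eta|}P^b_\eta$.

Put $w=(\cE_x+\cE_y)^{-3/2}$ and $\|g\|_w^2=\mu^b(wg^2)$. By \eqref{eq:a-bound}, $\|g\|_w^2$ is comparable to $\mu(a_bg^2)$.

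\begin{lem}\label{lem:mehler}
For $\rho\in[\frac12,1)$ we have
\[
\|T_\rho g\|_w\leq C_\rho\|g\|_{L^2(\mu^b)},\qquad \|T_\rho g\|_{L^2(\mu^b)}\leq C_\rho\|g\|_w .
\]
Moreover, if $\|g\|_w<\infty$, then $\|T_\rho g-g\|_w\to0$ as $\rho\to1$.
\end{lem}
\begin{proof}
Let $t=1-\rho^2$. Up to a constant, $w$ is the power $-3$ of the length of $(\sv_x,\sv_y)\in\bR^{2d+4}$. Hence
\begin{equation}\label{eq:Tw}
T_\rho(w^{-1})\leq C(w^{-1}+t^{3/2}),\qquad T_\rho w\leq Ct^{-3/2},
\end{equation}
with $C$ independent of $\rho$. For the second bound, split the expectation according to whether the length exceeds $\sqrt t$. On the ball of radius $\sqrt t$, use that the Gaussian density is at most $Ct^{-d-2}$ and that $2d+4>3$.

By Jensen's inequality and symmetry, $\mu^b(w(T_\rho g)^2)\leq\mu^b(g^2\,T_\rho w)$. This gives the first estimate.

Since $w^{-1}$ has all moments, H\"older's inequality gives $\|g\|_{L^p(\mu^b)}\leq C_p\|g\|_w$ for every $p<2$. Nelson's inequality \cite{Ne} states that $\|T_\rho g\|_{L^2}\leq\|g\|_{L^{1+\rho^2}}$. This gives the second estimate.

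Finally, by the Schwarz inequality, $(T_\rho g)^2\leq T_\rho(wg^2)\,T_\rho(w^{-1})$. Using symmetry and then \eqref{eq:Tw} twice,
\[
\|T_\rho g\|_w^2\leq\mu^b\big(wg^2\,T_\rho(w\,T_\rho(w^{-1}))\big)\leq C\mu^b\big(wg^2\,T_\rho(1+t^{3/2}w)\big)\leq C\|g\|_w^2 ,
\]
uniformly in $\rho$. So it is enough to prove the convergence for bounded continuous local $g$, which are dense. For these it follows by dominated convergence, as $w\in L^1(\mu^b)$.
\end{proof}

For $\xi\in\cH_1$ define
\[
c_b(\zeta)=\frac{\mu^b(\xi_bP^b_\zeta)}{\mu^b((P^b_\zeta)^2)},\qquad \xi^{(n)}_b=\sum_{|\zeta|=n}c_b(\zeta)P^b_\zeta .
\]
The function $T_\rho\xi_b$ is in $L^2(\mu^b)$ and has coefficients $\rho^{2|\zeta|}c_b(\zeta)$. Hence $\sum_{|\zeta|=n}c_b(\zeta)^2<\infty$. On functions of degree $n$ the operator $T_\rho$ is a multiple of the identity. So Lemma \ref{lem:mehler} and \eqref{eq:norms} give
\begin{equation}\label{eq:l2}
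\big\|\xi^{(n)}\big\|_1^2\leq C_n\sum_i\sum_{|\zeta|=n}c_{b_i}(\zeta)^2 ,
\end{equation}
where $\|\cdot\|_1$ is the norm of $\cH_1$.

\begin{lem}\label{lem:degree}
If $\xi$ is closed and $n\geq1$, then $\xi^{(n)}\in\cX_1$.
\end{lem}
\begin{proof}
Consider the graph whose vertices are the configurations of $n+1$ particles. It has an edge from $\zeta+\delta_y$ to $\zeta+\delta_x$ for each bond $b=(x,y)$ and each $\zeta$ with $|\zeta|=n$. Given a closed path in this graph, let $k_b(\zeta)$ be the signed number of times it crosses that edge. Put
\[
Q_b=\sum_\zeta k_b(\zeta)\,P^b_\zeta\big/\mu^b\big((P^b_\zeta)^2\big).
\]
By \eqref{eq:DP}, for every $\eta$,
\[
\mu\Big(P_\eta\sum_bD_b^*(\cE_x\cE_yQ_b)\Big)=\alpha^2\sum_b\big[k_b(\eta-\delta_x)-k_b(\eta-\delta_y)\big]=0,
\]
because the path enters $\eta$ as often as it leaves it. Thus $(Q_b)$ is a cycle, and closedness gives $\sum_{b,\zeta}k_b(\zeta)c_b(\zeta)=0$. As the path was arbitrary, there is a function $\phi$ on the vertices with
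\[
c_b(\zeta)=\phi(\zeta+\delta_x)-\phi(\zeta+\delta_y).
\]

Now label the particles, setting $\tilde\phi(z_0,\dots,z_n)=\phi(\delta_{z_0}+\dots+\delta_{z_n})$. For $k=(l,i)$, let $\partial_k$ be the forward difference in the variable $z_l$ in the direction $\uv_i$. Put $v_k=\partial_k\tilde\phi$. Then
\[
v_{(l,i)}(z_0,\dots,z_n)=-c_{b_i+z_l}\Big(\sum_{l'\neq l}\delta_{z_{l'}}\Big).
\]
The coefficients $c_b(\zeta)$ are invariant under simultaneous translations of $b$ and $\zeta$. So $v_k$ is a function on the quotient $A\cong\bZ^{\nu n}$ of $(\bZ^\nu)^{n+1}$ by the diagonal. Fixing $z_l=0$, we see that $\|v_k\|^2_{\ell^2(A)}$ lies between $\sum_{|\zeta|=n}c_{b_i}(\zeta)^2$ and $n!$ times this sum.

We have $\partial_kv_{k'}=\partial_{k'}v_k$. Let $s_k$ be the Fourier symbol of $\partial_k$ on the torus dual to $A$. Then $s_k\hat v_{k'}=s_{k'}\hat v_k$. The weight $\sum_k|s_k|^2$ vanishes only at the origin, which is a null set because $n\geq1$. Hence
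\[
\hat v_k=s_k\hat g\quad\text{a.e.},\qquad\text{where }\ \hat g=\sum\nolimits_{k'}\bar s_{k'}\hat v_{k'}\Big/\sum\nolimits_{k'}|s_{k'}|^2 .
\]
The function $\hat g$ is square integrable with respect to that weight, and trigonometric polynomials are dense in this weighted space. So there are finitely supported functions $g_q$ on $A$ with $\partial_kg_q\to v_k$ in $\ell^2(A)$ for all $k$, as $q\to\infty$. Taking real parts and averaging over the permutations of the labels, we may assume that $g_q$ is real and symmetric.

Then $g_q$ defines a translation invariant function $\phi_q$ of the unlabelled configuration, supported on finitely many translation classes. Let $F_q=\sum\phi_q(\eta)P_\eta$, summing over one representative of each class. Translations act freely on nonempty configurations, so \eqref{eq:DP} gives
\[
(\bD F_q)_b=\sum_{|\zeta|=n}\big[\phi_q(\zeta+\delta_x)-\phi_q(\zeta+\delta_y)\big]P^b_\zeta .
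\]
These coefficients converge to $c_b$ in $\ell^2$. Applying \eqref{eq:l2} to the difference, we get $\bD F_q\to\xi^{(n)}$ in $\cH_1$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:closed}}]
The subspace $\bR^\nu+\cX_1$ is closed in $\cH_1$. It contains $\xi^{(0)}$, which is constant, and every other $\xi^{(n)}$ by Lemma \ref{lem:degree}. By Lemma \ref{lem:mehler} the series $T_\rho\xi_b=\sum_n\rho^{2n}\xi^{(n)}_b$ converges in $L^2(\mu^b)$. Applying $T_\rho$ once more, the series $T_{\rho^2}\xi_b=\sum_n\rho^{4n}\xi_b^{(n)}$ converges in the norm $\|\cdot\|_w$. So $\sum_n\rho^{4n}\xi^{(n)}\in\bR^\nu+\cX_1$. By the last part of Lemma \ref{lem:mehler}, it tends to $\xi$ as $\rho\to1$.
\end{proof}

\section{Computing the conductivity}\label{sec:cond}

The squared distance from $p\in\bR^\nu$ to $\cX_\vt$ is a quadratic form in $p$. Since $a$ is symmetric, this form is invariant under permutations and reflections of the coordinates. It is therefore a multiple of $|p|^2$. By \eqref{eq:kappa} and the homogeneity of $a$,
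\begin{equation}\label{eq:dist}
\operatorname{dist}(p,\cX_\vt)^2=\kappa_\vt|p|^2,\qquad\kappa_\vt:=\kappa\sqrt\vt .
\end{equation}

To read off the constant part of a closed form, we need a bounded flux whose divergence is an exact lattice gradient. Set\footnote{This choice was suggested by the jump rates of the harmonic processes of \cite{FGK}.}
\[
\Psi(r)=\int_0^re^{-t}\big(1-\tfrac tr\big)^{\alpha-1}dt,\qquad\sigma_b=\Psi(\cE_x)\Psi(\cE_y),\qquad\Phi(\vt)=\frac\vt{1+\vt}.
\]

\begin{lem}\label{lem:flux}
We have $D_b^*\sigma_b=\Psi(\cE_y)-\Psi(\cE_x)$ and $\mu_\vt(\Psi(\cE_0))=\Phi(\vt)$. The function $\sigma_b/\sqrt{a_b}$, set equal to zero where $\cE_x\cE_y=0$, is continuous and bounded by $C(\cE_x+\cE_y)^{1/4}$. The functional $\xi\mapsto\mu_\vt(\sigma_{b_i}\xi_i)$ is continuous on $\cH_\vt$ and vanishes on $\cX_\vt$.
\end{lem}
\begin{proof}
Since $r^{\alpha-1}\Psi(r)=e^{-r}\int_0^re^vv^{\alpha-1}dv$, we have $(r^{\alpha-1}\Psi)'=r^{\alpha-1}(1-\Psi)$. This gives the formula for $D_b^*\sigma_b$. Integrating the same identity against $e^{-r/\vt}$ gives $\vt^{-1}\mu_\vt(\Psi)=1-\mu_\vt(\Psi)$, and hence the mean.

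As $\alpha\geq1$, we have $0\leq\Psi(r)\leq\min\{r,1\}$. So \eqref{eq:a-bound} yields
\[
\sigma_b^2/a_b\leq C(\cE_x+\cE_y)^{1/2}\min\{\cE_x,\cE_y,1\}.
\]
This proves the claims on $\sigma_b/\sqrt{a_b}$ and the continuity of the functional.

Finally, for a local polynomial $F$,
\[
\mu_\vt\big(\sigma_{b_i}(\bD F)_i\big)=\sum_z\Big[\operatorname{Cov}_{\mu_\vt}\big(\Psi(\cE_{\uv_i-z}),F\big)-\operatorname{Cov}_{\mu_\vt}\big(\Psi(\cE_{-z}),F\big)\Big].
\]
Only finitely many of these covariances are nonzero, and the sum telescopes to zero.
\end{proof}

\begin{lem}\label{lem:kappa}
$0<\kappa<\mu(a_{b_1})$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:flux} and the Schwarz inequality, for every local polynomial $F$,
\[
\Phi(1)^2=\mu\big(\sigma_{b_1}(1+(\bD F)_1)\big)\leq\mu(\sigma_{b_1}^2/a_{b_1})^{1/2}\,\|\uv_1+\bD F\|_1 .
\]
Hence $\kappa>0$. The choice $F=0$ gives $\kappa\leq\mu(a_{b_1})$, with equality only if $\uv_1\perp\cX_1$.

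Suppose this is the case. By \eqref{eq:Dstar}, $j(r,s)=\alpha(s-r)G-rs(\partial_s-\partial_r)G$. This function is antisymmetric, homogeneous of degree $-\frac12$ and square integrable for $\mu$. Also $j(0,s)=\alpha sG(0,s)$ is finite and nonzero for $s>0$.

Take $F=F_1(\cE_0)F_2(\cE_{\uv_1})$, where $F_1,F_2$ are polynomials of zero mean. In the scalar product of $\uv_1$ and $\bD F$ only the translate $z=0$ contributes, so $\mu(j(\cE_0,\cE_{\uv_1})F)=0$. It follows that $j$ is the sum of a function of $r$ and a function of $s$. By homogeneity and antisymmetry, $j=c(r^{-1/2}-s^{-1/2})$ for a constant $c$. This contradicts the value of $j(0,s)$.
\end{proof}

\begin{lem}\label{lem:harmonic}
If $\xi\in\cH_\vt$ is closed and orthogonal to $\cX_\vt$, then there is $p\in\bR^\nu$ such that
\[
\|\xi\|^2_\vt=\kappa_\vt|p|^2,\qquad\mu_\vt(a_{b_i}\xi_i)=\kappa_\vt p_i,\qquad\mu_\vt(\sigma_{b_i}\xi_i)=\Phi(\vt)^2p_i .
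\]
\end{lem}
\begin{proof}
By Proposition \ref{prop:closed}, $\xi\in p+\cX_\vt$ for some $p$. Hence $\xi$ is the orthogonal projection of $p$ on $\cX_\vt^\perp$. The first two identities are \eqref{eq:dist} and its polarization. The third follows from Lemma \ref{lem:flux}, since $\mu_\vt(\sigma_{b_i})=\Phi(\vt)^2$.
\end{proof}

\section{The hydrodynamic limit: local structure}\label{sec:local}

For each $N$, let $f_0$ be a probability density with respect to $\mu$ on $(0,\infty)^{\Lambda_N}$. We assume that $f_0$ is bounded and bounded away from zero, not necessarily uniformly in $N$, and that
\begin{equation}\label{eq:apriori}
\mu(f_0\ln f_0)+\mu\Big(f_0\sum_x\cE_x\Big)\leq CN^\nu .
\end{equation}
From now on $f_t$ denotes the density at time $N^2t$, and we put
\[
U^N_b=N\sqrt{a_b}\,\frac{D_bf_t}{f_t}.
\]
Fix $T>0$. Consider the measure $N^{-\nu}dt\,f_t\,d\mu$ on triples $(t,x,\cE)$ with $t\in[0,T]$ and $x\in\Lambda_N$. Push it forward by
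\[
(t,x,\cE)\mapsto\big(t,\ x/N,\ \tau_x\cE,\ (U^N_{b+x}(t,\cE))_b\big).
\]
We denote the coordinates of the target space by $(t,u,\cE,(U_b))$, and the integral against the image measure by $\la\cdot\ra_N$. For example,
\[
\la\vf\,U_b\ra_N=\frac1{N^\nu}\sum_{x\in\Lambda_N}\int_0^T\mu\big(f_t\,\vf(t,\tfrac xN,\tau_x\cE)\,U^N_{b+x}\big)\,dt .
\]
Conservation of energy, Lemma \ref{lem:density}\,a) and \eqref{eq:apriori} give
\begin{equation}\label{eq:moments}
\la\cE_z\ra_N+\la U_b^2\ra_N\leq C\qquad\text{for all }z,b .
\end{equation}
By Lemma \ref{lem:density}\,c), if $W(t,u,\cE)$ is local and as in that lemma, then for large $N$
\begin{equation}\label{eq:ibp}
\la a_b^{-1/2}W\,U_b\ra_N=N\la D_b^*W\ra_N .
\end{equation}

The measures $\la\cdot\ra_N$ are tight for the product topology, by \eqref{eq:moments}. In this section we work along any subsequence on which they converge weakly, and we call the limit $\la\cdot\ra$. Its $(t,u)$ marginal is Lebesgue measure. It is invariant under the shifts of $(\cE,(U_b))$, and $\la U_b^2\ra\leq\liminf\la U_b^2\ra_N$.

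Let $\vf(t,u,\cE)$ be continuous and depend only on the energies in a finite set $\sB$. Write $S_\sB=\sum_{z\in\sB}\cE_z$. By \eqref{eq:moments} and uniform integrability,
\begin{equation}\label{eq:conv}
\begin{aligned}
\la\vf\ra_N&\to\la\vf\ra&&\text{if }|\vf|\leq C(1+S_\sB)^{1/2},\\
\la\vf\,U_b\ra_N&\to\la\vf\,U_b\ra&&\text{if }|\vf|\leq C(1+S_\sB)^{1/4}.
\end{aligned}
\end{equation}
The second line applies in particular to $\sqrt{a_b}$ and to $\sigma_b/\sqrt{a_b}$.

Let $\sB_\ell=\{-\ell,\dots,\ell\}^\nu$, and let $\vt_\ell=S_{\sB_\ell}/(\alpha|\sB_\ell|)$ be the empirical temperature in this box.

\begin{lem}\label{lem:le}
Under $\la\cdot\ra$ the limit $\vt=\lim_\ell\vt_\ell\in[0,\infty)$ exists almost surely. The conditional law of $\cE$ given $(t,u,\vt)$ is $\mu_\vt$.
\end{lem}
\begin{proof}
Fix $b=(x,y)$ and put $s=\cE_x+\cE_y$. Let $\chi$ be a smooth compactly supported function of $t,u,s$ and of finitely many energies other than $\cE_x,\cE_y$. For an integer $k\geq0$, apply \eqref{eq:ibp} to $W=\cE_x\cE_y\,\cE_x^k\chi$. The left side is bounded in $N$, so $\la D_b^*W\ra=0$. By \eqref{eq:Dstar} this reads
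\[
\big\la\chi\,[(\alpha+k)s\,\cE_x^k-(2\alpha+k)\cE_x^{k+1}]\big\ra=0 .
\]
This recursion determines the conditional moments of $\cE_x\in[0,s]$ given $t,u,s$ and the other energies. They are those of $s$ times a $\operatorname{Beta}(\alpha,\alpha)$ variable.

Set $\sv_z=\sqrt{2\cE_z}\,n_z$, where the $n_z$ are independent uniform unit vectors in $\bR^d$, independent of everything else. Since $\alpha=d/2$, we have just shown that $(\sv_x,\sv_y)$ is conditionally uniform on its sphere in $\bR^{2d}$. So, given $(t,u)$, the law of $(\sv_z)$ is invariant under the orthogonal group acting on $(\sv_x,\sv_y)$, for every bond. These groups generate all the orthogonal transformations of finitely many coordinates.

By the theorem of Schoenberg and Freedman \cite[Chapter 1]{Ka}, an infinite sequence with this invariance is a mixture of i.i.d.\ centered Gaussian sequences with variance $\vt\in[0,\infty)$. Hence, given $(t,u)$, the law of $\cE$ is a mixture of the $\mu_\vt$. The law of large numbers identifies $\vt$ with $\lim\vt_\ell$.
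\end{proof}

Let $Y$ be the distribution of $(t,u,\vt)$ under $\la\cdot\ra$. Let $\bar U_b$ be the conditional expectation of $U_b$ given $(t,u,\cE)$. Shift invariance gives $\bar U_{b+z}=\tau_z\bar U_b$. So, for $Y$-almost every $(t,u,\vt)$ with $\vt>0$, the formula $\xi_b=\bar U_b/\sqrt{a_b}$ defines an element $\xi=\xi(t,u,\vt)$ of $\cH_\vt$.

\begin{lem}\label{lem:limitform}
For $Y$-almost every $(t,u,\vt)$ with $\vt>0$, the form $\xi$ is closed and orthogonal to $\cX_\vt$.
\end{lem}
\begin{proof}
Let $g\in\cC^\infty_c([0,T]\times\bT^\nu\times[0,\infty))$ and set $g_\ell=g(t,u,\vt_\ell)$. Fix $\chi\in\cC^\infty_c([0,\infty))$ equal to $1$ near $0$. For a box $\sB$ and $k\in\bN$ put $\chi_k=\chi(S_\sB/k)$.

Let $(Q_b)$ be a cycle. Choose $\sB$ to contain all the bonds and all the variables involved, and take $\ell$ with $\sB\subset\sB_\ell$. For these bonds $D_b(g_\ell\chi_k)=0$. Hence the functions $W_b=g_\ell\chi_k\cE_x\cE_yQ_b$ satisfy $\sum_bD_b^*W_b=0$, and \eqref{eq:ibp} gives
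\[
\sum_b\la a_b^{-1/2}W_b\,U_b\ra_N=0 .
\]
The functions $a_b^{-1/2}W_b$ are continuous and bounded uniformly in $\ell$, and they vanish at $\cE\equiv0$. Letting $N\to\infty$ and then $\ell\to\infty$, we obtain
\[
\int_{\{\vt>0\}} g(t,u,\vt)\sum_b\mu_\vt(\chi_k\cE_x\cE_yQ_b\,\xi_b)\,dY=0 .
\]
As $g$ is arbitrary, the sum vanishes $Y$-almost everywhere, for all $k$ at once. Let $k\to\infty$, and let $(Q_b)$ run through a countable basis of the cycles. This proves that $\xi$ is closed.

Next let $F$ be a polynomial in the energies of $\sB$, and set $F_k=\chi_kF$ and $\tilde F=g_\ell F_k$. Apply Lemma \ref{lem:density}\,b), with time multiplied by $N^2$, to
\[
\vf_t(\cE)=N^{-\nu-1}\sum_x\tilde F(t,\tfrac xN,\tau_x\cE).
\]
Both $\vf_t$ and $\partial_t\vf_t$ are $O(N^{-1})$. Therefore
\[
\sum_i\Big\la\sqrt{a_{b_i}}\,U_{b_i}\sum_zD_{b_i}\big[\tilde F(t,u+\tfrac zN,\tau_z\cE)\big]\Big\ra_N=O(N^{-1}).
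\]
By \eqref{eq:conv} it follows that $\sum_i\la\sqrt{a_{b_i}}\,U_{b_i}(\bD\tilde F)_i\ra=0$. Now
\[
(\bD\tilde F)_i=\sum_z(\tau_zg_\ell)\,D_{b_i}\tau_zF_k+\sum_z(\tau_zF_k)\,D_{b_i}\tau_zg_\ell .
\]
A term of the second sum is nonzero only if exactly one endpoint of $b_i$ lies in $z+\sB_\ell$. There are $O(\ell^{\nu-1})$ such terms, each of size $O(\ell^{-\nu})$. The first sum has a bounded number of terms. As $\ell\to\infty$ it converges boundedly, almost surely, to $g(t,u,\vt)(\bD F_k)_i$.

We conclude as before that $\xi\perp\bD F_k$ for $Y$-almost every point with $\vt>0$. By dominated convergence, $\bD F_k\to\bD F$ in $\cH_\vt$ for every $\vt>0$. It remains to let $F$ run through the monomials.
\end{proof}

Let $p=p(t,u,\vt)$ be the vector given by Lemma \ref{lem:harmonic}, and put $p=0$ where $\vt=0$. It is measurable, since $p_i=\mu_\vt(a_{b_i}\xi_i)/\kappa_\vt$. The next lemma collects all that we need about the limit.

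\begin{lem}\label{lem:summary}
For every smooth vector field $J:[0,T]\times\bT^\nu\to\bR^\nu$,
\begin{gather}
\sum_i\la U_{b_i}^2\ra\geq\int\kappa_\vt|p|^2\,dY,\qquad
\sum_i\la J_i\sqrt{a_{b_i}}\,U_{b_i}\ra=\int\kappa_\vt\,p\cdot J\,dY,\label{eq:s1}\\
\int\Phi(\vt)^2\,p\cdot J\,dY=-\int\Phi(\vt)\dive J\,dY .\label{eq:s2}
\end{gather}
\end{lem}
\begin{proof}
Both $\sqrt{a_b}$ and $\sigma_b/\sqrt{a_b}$ vanish at $\cE\equiv0$. So \eqref{eq:s1} follows from Jensen's inequality and Lemmata \ref{lem:harmonic} and \ref{lem:limitform}. By \eqref{eq:ibp}, Lemma \ref{lem:flux} and a summation by parts,
\[
\sum_i\la J_i\,a_{b_i}^{-1/2}\sigma_{b_i}U_{b_i}\ra_N=\sum_i\Big\la N\big[J_i(t,u-\tfrac{\uv_i}N)-J_i(t,u)\big]\Psi(\cE_0)\Big\ra_N .
\]
Let $N\to\infty$ using \eqref{eq:conv}. By Lemma \ref{lem:harmonic} the left side tends to the left side of \eqref{eq:s2}. By Lemmata \ref{lem:flux} and \ref{lem:le} the right side tends to the right side of \eqref{eq:s2}.
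\end{proof}

\section{The hydrodynamic limit: relative entropy}\label{sec:entropy}

Recall that $\varrho_N(t)$ is the law at time $N^2t$ of the mesoscopic process started from $\varrho_N$, and that $\theta$ solves \eqref{eq:heat}. Set
\[
\fh_N(t)=N^{-\nu}\Ent\big(\varrho_N(t)\,|\,\mu^N_{\theta(t)}\big),\qquad I(z)=z-1-\ln z .
\]
We start with a large deviation bound. It controls both the oscillations of the local temperature and the concentration of energy. The notation is that of section \ref{sec:local}, with $\varrho_N=f_0\mu$.

\begin{lem}\label{lem:ld}
For each $\ell$,
\[
\limsup_{N\to\infty}\big\la I(\vt_\ell/\theta)\big\ra_N\leq\frac4\alpha\limsup_{N\to\infty}\int_0^T\fh_N(t)\,dt+\frac{CT}{|\sB_\ell|}.
\]
\end{lem}
\begin{proof}
Fix $t$. Put $n=\alpha|\sB_\ell|$ and $Z_x=n^{-1}\sum_{z\in x+\sB_\ell}\cE_z/\theta(t,z/N)$. Under $\mu^N_{\theta(t)}$ the variable $Z_x$ has a Gamma law of shape $n$ and mean $1$. So
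\[
\mu^N_{\theta(t)}\big(e^{nI(Z_x)/2}\big)=\Big(\frac{2n}e\Big)^{n/2}\frac{\Gamma(n/2)}{\Gamma(n)}\leq C
\]
by Stirling's formula, uniformly in $n\geq1$.

For large $N$, choose a set $A\subset\Lambda_N$ with $|A|\geq N^\nu/(2|\sB_\ell|)$ such that the boxes $x+\sB_\ell$, $x\in A$, are disjoint. The $Z_x$, $x\in A$, are then independent under $\mu^N_{\theta(t)}$. The entropy inequality gives
\[
\frac n2\sum_{x\in A}\mu\big(f_t\,I(Z_x)\big)\leq N^\nu\fh_N(t)+C|A| .
\]
Averaging over the translates of $A$, we get
\[
N^{-\nu}\sum_x\mu\big(f_tI(Z_x)\big)\leq\frac4\alpha\,\fh_N(t)+\frac Cn .
\]
Finally, $\tau_x\vt_\ell/\theta(t,x/N)=Z_x(1+O(\ell/N))$. So replacing $Z_x$ by this ratio changes $I$ by $O(\ell/N)(1+Z_x)$, which is negligible by \eqref{eq:moments}.
\end{proof}

\begin{prop}\label{prop:entropy}
If \eqref{eq:init} holds, then $\fh_N(t)\to0$ for every $t\geq0$.
\end{prop}
\begin{proof}
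Fix $T_*>0$. The constants below may depend on $T_*$ and $\theta$. Put $\lambda=-1/\theta$, so that \eqref{eq:heat} becomes $\alpha\partial_t\theta=\dive(\kappa_\theta\nabla\lambda)$. If $f_t$ is the density of $\varrho_N(t)$, then
\begin{equation}\label{eq:entformula}
N^\nu\fh_N(t)=\mu(f_t\ln f_t)-\sum_x\big(1+\lambda(t,\tfrac xN)\big)\mu(f_t\cE_x)+\alpha\sum_x\ln\theta(t,\tfrac xN).
\end{equation}
The entropy inequality and \eqref{eq:init} bound the mean total energy by $CN^\nu$. Then \eqref{eq:entformula} at $t=0$ gives \eqref{eq:apriori}.

We may assume that $f_0$ is bounded and bounded away from zero. Indeed, let $f_0^k$ be the normalization of $\min\{f_0,k\}+k^{-1}$. At fixed $N$, as $k\to\infty$, the initial relative entropy converges by dominated convergence. The law at time $t$ converges in total variation, and relative entropy is lower semicontinuous. So, for a given $t$, it suffices to prove the statement for $f_0^{k_N}$ with $k_N$ large enough.

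By \eqref{eq:entformula} and Lemma \ref{lem:density}, $\fh_N$ is bounded on $[0,T_*]$ uniformly in $N$. Put $\fh=\limsup_N\fh_N$ and fix $T\in(0,T_*]$. Choose a subsequence along which $\fh_N(T)\to\fh(T)$ and the measures $\la\cdot\ra_N$ converge. We use Lemma \ref{lem:density}\,a), b) in \eqref{eq:entformula}, together with $\partial_t\ln\theta=\theta\,\partial_t\lambda$. This gives the exact identity
\[
\fh_N(T)-\fh_N(0)=\sum_i\big\la-U_{b_i}^2+(\partial_i^N\lambda)\sqrt{a_{b_i}}\,U_{b_i}\big\ra_N-\big\la\partial_t\lambda\,(\cE_0-\alpha\theta)\big\ra_N ,
\]
where $\partial^N_i\lambda=N[\lambda(t,u+\uv_i/N)-\lambda(t,u)]$. By \eqref{eq:conv} and \eqref{eq:s1},
\begin{equation}\label{eq:step1}
\fh(T)\leq\int\kappa_\vt\big(p\cdot\nabla\lambda-|p|^2\big)\,dY+\limsup_N\big\la-\partial_t\lambda\,(\cE_0-\alpha\theta)\big\ra_N .
\end{equation}

We now eliminate $p$. Let $\gamma(t,u)=\kappa_\theta/\Phi(\theta)^2$, a smooth positive function. Apply \eqref{eq:s2} with $J=\gamma\nabla\lambda$ and complete the square:
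\[
\begin{split}
\int\kappa_\vt\big(p\cdot\nabla\lambda-|p|^2\big)dY
&=\int\Big[\big(\kappa_\vt+\gamma\Phi(\vt)^2\big)\,p\cdot\nabla\lambda-\kappa_\vt|p|^2+\Phi(\vt)\dive(\gamma\nabla\lambda)\Big]dY\\
&\leq\int K(t,u,\vt)\,dY .
\end{split}
\]
Here $K(t,u,0)=0$ and, for $\vt>0$,
\[
K(t,u,\vt)=\Phi(\vt)\dive(\gamma\nabla\lambda)+\gamma\Phi(\vt)^2|\nabla\lambda|^2+\frac{\big(\kappa_\vt-\gamma\Phi(\vt)^2\big)^2}{4\kappa_\vt}|\nabla\lambda|^2 .
\]
The function $K$ is continuous, smooth for $\vt>0$, and bounded by $C(1+\sqrt\vt)$. By the choice of $\gamma$, its last term vanishes to second order at $\vt=\theta(t,u)$. Using $\Phi'(\vt)=\Phi(\vt)^2/\vt^2$ and $\nabla\theta=\theta^2\nabla\lambda$, we find
\begin{equation}\label{eq:K}
\begin{split}
K(t,u,\theta)&=\dive\big(\Phi(\theta)\gamma\nabla\lambda\big),\\
\partial_\vt K(t,u,\theta)&=\theta^{-2}\dive\big(\Phi(\theta)^2\gamma\nabla\lambda\big)=\theta^{-2}\dive(\kappa_\theta\nabla\lambda)=\alpha\,\partial_t\lambda .
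\end{split}
\end{equation}
The last equality is where the heat equation enters. It follows that
\[
R(t,u,\vt):=K(t,u,\vt)-K(t,u,\theta)-\alpha\,\partial_t\lambda\,(\vt-\theta)
\]
is $O((\vt-\theta)^2)$ for $\vt/\theta\in[\frac12,2]$, and $O(1+\vt)$ everywhere. Hence
\begin{equation}\label{eq:R}
|R(t,u,\vt)|\leq C\,I(\vt/\theta).
\end{equation}

It remains to express \eqref{eq:step1} in terms of $R$. By \eqref{eq:conv}, Lemma \ref{lem:le} and uniform integrability,
\[
\int K\,dY=\lim_\ell\lim_N\la K(t,u,\vt_\ell)\ra_N .
\]
By the first line of \eqref{eq:K}, $K(t,u,\theta)$ has zero integral over $\bT^\nu$, so $\la K(t,u,\theta)\ra_N\to0$. By smoothness of $\lambda$ and \eqref{eq:moments}, $\la\partial_t\lambda\,(\cE_0-\alpha\vt_\ell)\ra_N=O(\ell/N)$. Therefore \eqref{eq:step1}, \eqref{eq:R}, Lemma \ref{lem:ld} and Fatou's lemma give
\[
\fh(T)\leq\limsup_\ell\limsup_N\la R(t,u,\vt_\ell)\ra_N\leq C\int_0^T\fh(t)\,dt .
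\]
This holds for every $T\leq T_*$ with the same constant, and $\fh$ is bounded. By Gronwall's inequality $\fh\equiv0$.
\end{proof}

\appendix

\section{The averaging theorem}\label{app:av}

Let $X_1$ be the generator of the geodesic flow in the first factor of $(T^1M)^2$. Functions on $M$ are regarded as functions on $T^1M$. For $r,s>0$ define
\begin{equation}\label{eq:a-def}
a(r,s)=r\int_{-\infty}^\infty(m\otimes m)\Big((X_1V)\circ\big(g^{t\sqrt{2r}}\times g^{t\sqrt{2s}}\big)\cdot X_1V\Big)\,dt .
\end{equation}
The following statement combines Proposition 7.4 of \cite{DL}, the identification of the coefficients in their Lemma 8.1, and their Remark 2.4 on general graphs.\footnote{The numbering is that of the arXiv version. These results hold for all $d\geq2$. The restriction $d\geq3$ enters \cite{DL} only through the last assertion of Lemma 8.1 and its use in Section 9, and we use neither.}

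\begin{thm}[\cite{DL}]\label{thm:DL}
Let $d\geq2$ and $T>0$. Suppose that the initial energies $E_x>0$ are deterministic and that $(\omega_x)$ has a $\cC^1$ density. For each sufficiently small $\delta>0$ there is a modification of the flow of $H_\ve$ which agrees with it until some energy reaches $\delta$, and has the following property. The laws $\bP_{\ve,\delta}$ of its rescaled energies $\{e_x(\ve^{-2}t)\}_{t\leq T}$ converge weakly, as $\ve\to0$, to the law $\tilde\bP_\delta$ of a diffusion. Until some coordinate reaches $\delta$, this diffusion solves \eqref{eq:sde} with $a$ given by \eqref{eq:a-def}.
\end{thm}

\section{The properties of $a$}\label{app:a}

We use two known facts. The first is exponential mixing \cite{Do,Li1}: there are $C,c>0$ such that, for all $f,f'\in\cC^1(T^1M)$ and $t\in\bR$,
\begin{equation}\label{eq:mix}
|m(f\circ g^t\cdot f')-m(f)m(f')|\leq Ce^{-c|t|}\|f\|_{\cC^1}\|f'\|_{\cC^1}.
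\end{equation}
For $f,f'\in\cC^\infty(M)$ of zero mean, put $\Pi(f,f')=\int_\bR m(f\circ g^t\cdot f')\,dt$. The second fact is that
\begin{equation}\label{eq:inj}
\Pi(f,f)=0\quad\Longrightarrow\quad f=0 .
\end{equation}
Indeed, zero variance makes $f$ a coboundary for the flow, and a function of the position alone which is a coboundary vanishes by \cite[Corollary 1.4]{CS}. This argument is given in the proof of \cite[Lemma B.1]{DL}.

\begin{lem}\label{lem:a}
Under \eqref{eq:nondeg} we have $a(r,s)=rs\,G(r,s)$, where $G$ is symmetric, homogeneous of degree $-\frac32$, and smooth and strictly positive on $[0,\infty)^2\setminus\{0\}$.
\end{lem}
\begin{proof}
Call $W\in\cC^\infty(M^2)$ \emph{centered} if its integral in either variable vanishes identically. For centered $W,W'$ set
\[
C_{W,W'}(t_1,t_2)=(m\otimes m)\big(W\circ(g^{t_1}\times g^{t_2})\cdot W'\big).
\]
Apply \eqref{eq:mix} in one factor, keeping the other fixed. This shows that $C_{W,W'}$ and all its derivatives are $O(e^{-c\max\{|t_1|,|t_2|\}})$. The function $C_{W,W}$ is positive definite, so its Fourier transform is a nonnegative Schwartz function. In particular, $\Pi_2(W,W')=\int_{\bR^2}C_{W,W'}$ is a nonnegative symmetric bilinear form.

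Write $V=V_0+V_1(q)+V_1(q')$, with $V_0$ centered and symmetric. By \eqref{eq:nondeg}, $V_0\neq0$. Write
\[
C_{V_0,V_0}(t_1,t_2)=\int_{\bR^2}e^{i(t_1k_1+t_2k_2)}\hat C(k_1,k_2)\,dk .
\]
The function $\hat C\geq0$ is symmetric. It is also even in each variable, because reversing the velocity of one particle preserves $m$ and $V_0$ and reverses the flow of that particle.

We claim that $\hat C(0,0)>0$. Otherwise $\Pi_2(V_0,V_0)=0$. By the Schwarz inequality, $\Pi_2(V_0,f\otimes f')=0$ for all smooth $f,f'$ of zero mean. The function $W_{f'}(q)=\Pi(V_0(q,\cdot),f')$ is smooth and has zero mean, and by Fubini's theorem
\[
\Pi(W_{f'},f)=\Pi_2(V_0,f\otimes f')=0 .
\]
Taking $f=W_{f'}$ and using \eqref{eq:inj}, we get $W_{f'}=0$ for every $f'$. Now fix $q$ and take $f'=V_0(q,\cdot)$. Using \eqref{eq:inj} again, we get $V_0(q,\cdot)=0$. This contradicts $V_0\neq0$ and proves the claim.

Next, insert $X_1V=X_1V_0+X_1V_1$ in \eqref{eq:a-def}. The mixed terms vanish, because $X_1V_0$ has zero mean in the second variable. The term containing only $V_1$ is the integral of a time derivative, and it vanishes by \eqref{eq:mix}. By the Fourier slice formula and the evenness of $\hat C$,
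\[
\begin{split}
a(r,s)&=-r\int_\bR(\partial_1^2C_{V_0,V_0})\big(t\sqrt{2r},t\sqrt{2s}\big)\,dt\\
&=4\pi\,rs\int_\bR y^2\,\hat C\big(y\sqrt{2s},y\sqrt{2r}\big)\,dy=:rs\,G(r,s).
\end{split}
\]
Symmetry and homogeneity of $G$ are clear from this formula. For $(r,s)\neq0$ the integral is finite. It is strictly positive, since $\hat C\geq0$ and $\hat C(0,0)>0$. It is a smooth function of $(\sqrt r,\sqrt s)\neq0$ which is even in each variable. By Whitney's theorem \cite{Wh} it is a smooth function of $(r,s)$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{Al} G. Allaire, \emph{Homogenization and two-scale convergence}, SIAM J. Math. Anal. {\bf 23} (1992), 1482--1518.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, Mathematical Physics 2000, Imperial College Press, 2000, 128--150.

\bibitem{BK} J. Bricmont, A. Kupiainen, \emph{Diffusion in energy conserving coupled maps}, Comm. Math. Phys. {\bf 321} (2013), 311--369.

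\bibitem{CLO} G. Canestrari, C. Liverani, S. Olla, \emph{Heat equation from a deterministic dynamics}, arXiv:2310.13338.

\bibitem{CS} C. Croke, V. Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology {\bf 37} (1998), 1265--1273.

\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. {\bf 147} (1998), 357--390.

\bibitem{DL} D. Dolgopyat, C. Liverani, \emph{Energy transfer in a fast-slow Hamiltonian system}, Comm. Math. Phys. {\bf 308} (2011), 201--225; arXiv:1010.3972.

\bibitem{FG} C. Franceschini, C. Giardin\`a, \emph{Stochastic duality and orthogonal polynomials}, Sojourns in Probability Theory and Statistical Physics III, Springer, 2019.

\bibitem{FGK} R. Frassek, C. Giardin\`a, J. Kurchan, \emph{Non-compact quantum spin chains as integrable stochastic particle processes}, J. Stat. Phys. {\bf 180} (2020), 135--171.

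\bibitem{FGW} T. Funaki, C. Gu, H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process}, arXiv:2404.12234.

\bibitem{FUY} T. Funaki, K. Uchiyama, H.-T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}, Nonlinear Stochastic PDEs, IMA Vol. Math. Appl. 77, Springer, 1996, 1--40.

\bibitem{GG} P. Gaspard, T. Gilbert, \emph{Heat conduction and Fourier's law by consecutive local mixing and thermalization}, Phys. Rev. Lett. {\bf 101} (2008), 020601.

\bibitem{Gr1} A. Grigor'yan, \emph{Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds}, Bull. Amer. Math. Soc. {\bf 36} (1999), 135--249.

\bibitem{Gr2} A. Grigor'yan, \emph{Heat Kernel and Analysis on Manifolds}, AMS and International Press, 2009.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. {\bf 118} (1988), 31--59.

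\bibitem{Ka} O. Kallenberg, \emph{Probabilistic Symmetries and Invariance Principles}, Springer, 2005.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{KOS} T. Komorowski, S. Olla, M. Simon, \emph{The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators}, arXiv:2609.11229.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, AMS, 1968.

\bibitem{Li1} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. {\bf 159} (2004), 1275--1312.

\bibitem{Li2} C. Liverani, \emph{Transport in partially hyperbolic fast-slow systems}, Proceedings of the ICM 2018; arXiv:1803.06137.

\bibitem{LOS} C. Liverani, S. Olla, M. Sasada, \emph{Diffusive scaling in energy Ginzburg-Landau dynamics}, arXiv:1509.06116.

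\bibitem{Ne} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. {\bf 12} (1973), 211--227.

\bibitem{Sas} M. Sasada, \emph{On the Green--Kubo formula and the gradient condition on currents}, Ann. Appl. Probab. {\bf 28} (2018), 2727--2739.

\bibitem{Sav} A. Savu, \emph{Closed and exact functions in the context of Ginzburg--Landau models}, Canad. J. Math. {\bf 60} (2008), 685--702.

\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. 283, Longman, 1993, 75--128.

\bibitem{Wh} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. {\bf 10} (1943), 159--160.

\bibitem{Ya} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. {\bf 22} (1991), 63--80.

\end{thebibliography}
\end{document}
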